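\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\per}{^{\mathrm{per}}}
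\newcommand{\hin}{h_{\mathrm{in}}}
\newcommand{\gin}{\gamma_{\mathrm{in}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}

\title{Landau damping for the many-body Schr\"odinger equation at positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A quantum gas with $N$ particles per unit volume and a smooth pair interaction of strength $1/N$ is considered in dimension $d\geq3$, in a periodic box whose side may be an arbitrarily large power of $N$. The gas starts from a localised perturbation of a Penrose-stable homogeneous state, of a size that is small but independent of $N$. Its Schr\"odinger evolution is shown to follow the Hartree equation on the whole space, with error $N^{-1/2+\delta}$, up to times that are a power of $N$. In three dimensions this time is $N^{1/7-\delta}$. Nonlinear Landau damping follows for the particle system itself: the force field decays like $t^{-d-1}$ until it reaches the level of the statistical fluctuations. These fluctuations are described by the random phase approximation throughout. The result applies to fermions at positive temperature and is uniform in the semiclassical limit.
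\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The many-body problem and the Hartree equation}
A gas of quantum particles in the box $\T=\R^d/L\Z^d$, $d\geq3$, evolves by the \emph{many-body Schr\"odinger equation}
\begin{equation}\label{MB}
i\hbar\p_t\Gamma_t=[H,\Gamma_t],\qquad H=\sum_{j=1}^n\frac{|p_j|^2}{2}+\frac1N\sum_{1\leq i<j\leq n}w\per(x_i-x_j),\qquad p_j=-i\hbar\nabla_{x_j}.
\end{equation}
Here $\Gamma_t$ is a density matrix on $\bigoplus_{n\geq0}L^2(\T^n)$ that commutes with the particle number $n$. The kernel $w\in\cS(\R^d)$ is real and even. For a function $u$ of $x\in\R^d$, and possibly of other variables, the notation
\[
u^y:=u(\cdot-y),\qquad u\per:=\sum_{\ell\in L\Z^d}u^\ell
\]
is used. The large parameter $N$ measures the number of particles per unit volume, so that $n$ is of order $NL^d$. Fermions correspond to states carried by antisymmetric functions, and their usual high-density scaling is $N=\hbar^{-d}$.

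For large $N$ and $L$, the one-particle density matrix divided by $N$ is expected to solve the \emph{Hartree equation} $i\hbar\p_t\gamma=[|p|^2/2+w*\rho_\gamma,\gamma]$ on $\R^d$. Write the Wigner transform of $\gamma$ as $f_t(x,v)=g(v)+h_t(x,v)$, where $0\leq g\in\cS(\R^d)$ is a homogeneous steady state. The equation then reads
\begin{equation}\label{H}
(\p_t+v\cdot\nabla_x+\Theta[V_t])f_t=0,\qquad V_t=w*\rho_t,\qquad \rho_t=\int h_t\,dv,\qquad h_0=\hin,
\end{equation}
where, with $\widehat u(\xi)=\int e^{-i\xi\cdot x}u(x)\,dx$,
\begin{equation}\label{Theta}
\Theta[u]a(x,v):=\frac{i}{\hbar}\int\widehat u(\xi)e^{i\xi\cdot x}\Big(a\big(x,v-\tfrac{\hbar\xi}2\big)-a\big(x,v+\tfrac{\hbar\xi}2\big)\Big)\frac{d\xi}{(2\pi)^d}.
\end{equation}
This is the action of $\frac i\hbar[u(x),\cdot\,]$ on Weyl symbols. The following stability condition is taken from \cite{S1}.

\begin{definition}[Uniform Penrose condition]
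Set $\mathscr L(t,\xi):=\frac2\hbar\widehat w(\xi)\sin(\frac12\hbar t|\xi|^2)\widehat g(t\xi)$. The pair $(w,g)$ satisfies the uniform Penrose condition if, for some $c_{\mathrm P}>0$,
\begin{equation}\label{Penrose}
\Big|1+\int_0^\infty e^{-\lambda t}\mathscr L(t,\xi)\,dt\Big|\geq c_{\mathrm P}\qquad\text{for all }\operatorname{Re}\lambda\geq0,\ \xi\in\R^d,\ \hbar\in(0,1].
\end{equation}
\end{definition}

By \cite[Section~2.2]{S1}, the condition holds whenever $\widehat w\geq0$ and $g$ is radial and positive. Put $M:=\lceil(d+1)/2\rceil$, $\jb{x,v}:=(1+|x|^2+|v|^2)^{1/2}$ and $|h|_\sigma:=\sum_{|\alpha|\leq\sigma}\|\jb{x,v}^\sigma\p_{x,v}^\alpha h\|_{L^2}$. The main theorem of \cite{S1} contains the following statement.

\begin{theorem}[Smith]\label{Smith}
Assume \eqref{Penrose}. For every $j\in\mathbb N$ there are $\sigma\geq j$, $\ep_0>0$ and $C$, independent of $\hbar\in(0,1]$, with the following property. If $\hin$ is real and $|\hin|_\sigma\leq\ep\leq\ep_0$, then \eqref{H} has a unique global solution, and for some $h_\infty$ and all $t\geq0$,
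\begin{equation}\label{damping}
|\widehat{\rho_t}(\xi)|\leq C\ep\jb{\xi,t\xi}^{-j},\qquad
\big\|\jb v^M\big(h_t(x+tv,v)-h_\infty(x,v)\big)\big\|_{H^j}\leq C\ep\jb t^{-d/2}.
\end{equation}
\end{theorem}

In this theorem the limit $N\to\infty$ has been taken before the limit $t\to\infty$. The available derivations of the Hartree equation for a dense Fermi gas stop at times that are at most logarithmic in $N$. By then \eqref{damping} has reduced the field by only a power of $\log N$. The main result, Theorem~\ref{main}, shows that the particle system \eqref{MB} follows the damping until the field is as small as its statistical fluctuations.

\subsection{Existing results}
Nonlinear Landau damping for the Vlasov equation is due to Mouhot and Villani \cite{MV} on the torus. On the whole space with a screened interaction it is due to Bedrossian, Masmoudi and Mouhot \cite{BMM}. For the Hartree equation, the stability of homogeneous states was initiated by Lewin and Sabin \cite{LS} and developed in \cite{CHP,CdS,BHS}. Phase-mixing rates were obtained by You \cite{Y} at fixed $\hbar$, and by Smith \cite{S1} uniformly in $\hbar$. Since then, Smith \cite{S2} has proved a uniform-in-time semiclassical limit, and Nguyen and You \cite{NY} have included a small exchange term. All of these works take the mean-field equation as their starting point.

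The derivation of mean-field equations for fermions goes back to \cite{NS,Sp}. Quantitative results in a volume of order one include \cite{EESY,BPS} for pure states, \cite{BJPSS} for mixed states and \cite{CLS} for singular kernels. The random phase approximation for the dynamics of excitations of the Fermi ball is justified in \cite{BNPSS}. For extended gases the closest works are those of Fresta, Porta and Schlein, whose estimates are uniform in the volume. In \cite{FPS1} they prove a spatially averaged estimate, which for non-relativistic particles is restricted to short times. In \cite{FPS2} they treat local observables of pseudo-relativistic particles, with an error that grows like a double exponential in time. They leave the non-relativistic local problem open, because of its unbounded velocities.

For classical particles, the estimates of Braun and Hepp \cite{BH} reach times of order $\log N$, as do the sharp correlation bounds of Duerinckx \cite{D}. Han-Kwan and Nguyen \cite{HKN} showed that the mean-field approximation can fail on this scale near unstable equilibria, so longer times require a stability assumption. Powers of $N$ were reached by Caglioti and Rousset \cite{CR} for a class of stable \emph{stationary} solutions, and by Duerinckx and Saint-Raymond \cite{DSR} for a tagged particle in a gas at thermal equilibrium. No earlier result, classical or quantum, appears to follow a nonlinearly damped solution with a Hamiltonian particle system over such times.

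\subsection{Observables and initial states}
A symbol $b(x,v)=\sum_\xi e^{i\xi\cdot x}b_\xi(v)$, with $\xi\in(2\pi/L)\Z^d$, has the Weyl quantisation
\[
\Op(b):=\sum_\xi e^{i\xi\cdot x}\,b_\xi\big(p+\tfrac{\hbar\xi}2\big)\qquad\text{on }L^2(\T).
\]
Write $B_j$ for a one-particle operator $B$ acting on the $j$-th particle, and $(a,b):=\int_{\R^{2d}}ab\,dx\,dv$.

\begin{definition}[Empirical and fluctuation operators]
For a real symbol $a(x,v)$ that decays in $x$, set
\[
\mu(a):=\frac1N\sum_{j=1}^n\Op(a\per)_j,\qquad X_t(a):=\mu(a)-(f_t,a).
\]
The force field is $E(y):=-\frac1N\sum_j\nabla w\per(y-x_j)=\mu((\nabla w)^y)$. For a self-adjoint operator $Y$ and $m\in\mathbb N$, set $\|Y\|_{L^{2m}(\Gamma)}:=(\Tr\Gamma Y^{2m})^{1/2m}$.
\end{definition}

The last quantity is the $L^{2m}$ norm of the outcome of a measurement of $Y$ in the state $\Gamma$. If $a$ depends only on $x$, then $\mu(a)$ is a function of the positions, so suprema of such operators are well defined.

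\begin{definition}[Sub-Poissonian states]
Let $\gin:=(2\pi\hbar)^d\Op(g+\hin\per)$. The state $\Gamma_0$ is sub-Poissonian with profile $g+\hin$ if, for every bounded self-adjoint $B$ on $L^2(\T)$,
\begin{equation}\label{SP}
\Tr\big(\Gamma_0\,e^{\sum_jB_j}\big)\leq\exp\big(N\Tr\gin(e^B-1)\big).
\end{equation}
\end{definition}

Differentiating \eqref{SP} at $B=0$ shows that $N\gin$ is the one-particle density matrix of $\Gamma_0$. In particular $\gin\geq0$.

If $0\leq N\gin\leq1$, the fermionic gauge-invariant quasi-free state with this density matrix satisfies \eqref{SP}. Indeed, the left-hand side equals $\det(1+N\gin^{1/2}(e^B-1)\gin^{1/2})$, and $1+x\leq e^x$. The same inequality covers the product state $(\gin/\Tr\gin)^{\otimes n}$ of $n=N\Tr\gin$ distinguishable particles.

\subsection{Main result}
Let $\cC:=[-L/2,L/2]^d$ and
\[
\kappa:=\max\{d+4,\,2d\},
\]
so that $\kappa=7$ in three dimensions.

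\begin{theorem}[Many-body Landau damping]\label{main}
Let $d\geq3$ and let $w,g\in\cS(\R^d)$ be as above and satisfy \eqref{Penrose}. Fix $\delta\in(0,1/\kappa)$, $A\geq1$ and $m\in\mathbb N$. There exist $\sigma$, $\ep_0>0$ and $N_0$ such that the following holds.

Suppose that
\[
N\geq N_0,\qquad 0<\hbar\leq N^{-1/\kappa},\qquad N^{1/\kappa}\leq L\leq N^A.
\]
Let $\hin\in\cS(\R^{2d})$ be real with $|\hin|_\sigma\leq\ep\leq\ep_0$, and let $\Gamma_0$ be sub-Poissonian with profile $g+\hin$. Then, for all real $\varphi\in\cS(\R^d)$ and $b\in\cS(\R^{2d})$ and all
\[
0\leq t\leq T:=N^{1/\kappa-\delta},
\]
the solution $\Gamma_t$ of \eqref{MB} satisfies:
\begin{itemize}
\item Mean-field approximation: with $b^{y,r}(x,v):=b(x-y-rv,v)$,
\begin{equation}\label{T1}
\Big\|\sup_{y\in\cC}|X_t(\varphi^y)|\Big\|_{L^{2m}(\Gamma_t)}+\sup_{y\in\cC,\ 0\leq r\leq T}\|X_t(b^{y,r})\|_{L^{2m}(\Gamma_t)}\leq CN^{-1/2+\delta}.
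\end{equation}
\item Decay of the density and of the force:
\begin{align}
\Big\|\sup_y|\mu(\varphi^y)-(g,\varphi)|\Big\|_{L^{2m}(\Gamma_t)}&\leq\frac{C\ep}{\jb t^{d}}+CN^{-1/2+\delta},\label{T2}\\
\Big\|\sup_y|E(y)|\Big\|_{L^{2m}(\Gamma_t)}&\leq\frac{C\ep}{\jb t^{d+1}}+CN^{-1/2+\delta}.\label{T3}
\end{align}
\item Scattering: with $h_\infty$ as in \eqref{damping},
\begin{equation}\label{T4}
\big\|\mu(b^{0,t})-(g+h_\infty,b)\big\|_{L^{2m}(\Gamma_t)}\leq\frac{C\ep}{\jb t^{d/2}}+CN^{-1/2+\delta}.
\end{equation}
\end{itemize}
The constant $C$ depends only on $d,w,g,\delta,A,m,\varphi$ and $b$.
\end{theorem}

The second theorem identifies the fluctuations. Let $\Lambda:=N^{\delta/(10d)}$ and $\chi(v):=\chi_0(v/\Lambda)$, where $\chi_0\colon\R^d\to[0,1]$ is smooth, equals $1$ for $|v|\leq1$ and vanishes for $|v|\geq2$. For $0\leq s\leq\tau\leq T$, let $a_s=U(s,\tau)a_\tau$ solve
\begin{equation}\label{dual}
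(\p_s+v\cdot\nabla_x+\Theta[V_s])a_s+\chi(v)\,\phi_s[a_s](x)=0,\qquad \phi_s[a](y):=(f_s,\Theta[w^y]a).
\end{equation}
Apart from the cut-off at large velocities, this is the adjoint of the linearisation of \eqref{H} around $f$.

\begin{theorem}[Random phase approximation]\label{RPA}
In the setting of Theorem~\ref{main}, for $y\in\cC$ and $0\leq t\leq T$,
\[
\big\|e^{itH/\hbar}X_t(\varphi^y)e^{-itH/\hbar}-X_0\big(U(0,t)(\chi\varphi^y)\big)\big\|_{L^2(\Gamma_0)}\leq CN^{-1/2-\delta}.
\]
The same bound holds with $\varphi^y$ and $\chi\varphi^y$ both replaced by $b^{y,r}$, $0\leq r\leq T$.
\end{theorem}

\begin{remark}\label{example}
The theorems apply to the Fermi gas at any positive temperature, with any $w$ such that $\widehat w\geq0$, however large. Take $N=\hbar^{-d}$ and $g(v)=(2\pi)^{-d}(1+e^{\beta(|v|^2/2-\mu_0)})^{-1}$. For a small real $b\in\cS(\R^{2d})$, define $\hin$ through its Fourier transform in $x$:
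\[
\widehat{\hin}(\xi,v)=\sqrt g\,\big(v+\tfrac{\hbar\xi}2\big)\,\widehat b(\xi,v)\,\sqrt g\,\big(v-\tfrac{\hbar\xi}2\big).
\]
Then $N\gin=(2\pi)^d\sqrt g(p)(1+\Op(b\per))\sqrt g(p)$ lies between $0$ and $1$, and $\Gamma_0$ may be taken quasi-free. For fermions the restriction on $\hbar$ is automatic, since the Pauli principle forces $\hbar\lesssim N^{-1/d}$.
\end{remark}

\begin{remark}
The exponent $1/2$ in \eqref{T1} cannot be improved. In the example above, the variance of $\mu(\varphi)$ at time zero is $N^{-1}\Tr\varphi\per\gin\varphi\per(1-N\gin)$, which is of order $N^{-1}$. The first term in \eqref{T3} falls to $N^{-1/2}$ at time $N^{1/(2d+2)}$. Since $2d+2>\kappa$, this time is much shorter than $T$ when $\delta$ is small. In three dimensions, therefore, the force decays like $t^{-4}$ until $t\approx N^{1/8}$, and then stays below $CN^{-1/2+\delta}$ in the whole box until $t=N^{1/7-\delta}$.
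\end{remark}

\begin{remark}
The time $T$ is not claimed to be optimal, and it is far shorter than the expected collisional time $N$. The kernel must be smooth, so the screened Coulomb kernel allowed in \cite{S1} is not covered. In contrast with \cite{FPS1,FPS2}, the volume is limited to powers of $N$, and the initial state is close to a smooth homogeneous one.
\end{remark}

\subsection{Scales, norms and conventions}\label{prelim}
Set $R:=T\Lambda^{2d}=N^{1/\kappa}\Lambda^{-8d}$ and $k_*:=\lceil10d/\delta\rceil$. The hypotheses give
\begin{equation}\label{scales}
\hbar R\leq1,\qquad R/L\leq\Lambda^{-8d},\qquad R^d\leq N^{1/2},\qquad R^{2+d/2}\leq N^{1/2}\Lambda^{-28d},\qquad\Lambda^{k_*}\geq N.
\end{equation}
An unlabelled norm is the $L^2$ norm of a function or vector, or the norm of an operator. A symbol at time $s\in[0,T]$ with centre $c\in\R^d$ is measured by
\[
\|a\|_{k,s,c}:=\sum_{|\alpha|+|\beta|\leq k}\Big\|\omega_c^k\Big(\frac{\jb s\p_x}{R}\Big)^\alpha\Big(\frac{\p_v}R\Big)^\beta a\Big\|,\qquad
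\omega_c:=\Big\langle\frac{x-c}R,\frac v\Lambda\Big\rangle .
\]
The observables of the theorems satisfy
\begin{equation}\label{obsnorm}
\|\chi\varphi^y\|_{k,s,y}\lesssim\Lambda^{d/2},\qquad\|b^{y,r}\|_{k,s,y}\lesssim1\qquad(0\leq r,s\leq T).
\end{equation}

Implicit constants may depend on the fixed data and on orders of weights, derivatives and moments. They never depend on $N$, $\hbar$, $L$, times or centres. Each estimate holds once $\sigma$ and $N$ are large enough and $\ep$ is small enough in terms of the orders involved, and only finitely many orders are used. The symbol $o(1)$ refers to $N\to\infty$ and is uniform in the same sense. The notation $N^{O(1)}$ stands for $CN^{C_0}$, where the \emph{exponent} $C_0$ depends only on $d$ and $A$.

The kernel is factorised as
\[
w=w_1*w_2,\qquad w_1,w_2\in\cS(\R^d)\text{ real and even},
\]
by the infinite product device of \cite{DM}. Let $\Pi(\xi)=\prod_{j\geq1}(1+|\xi|^2/r_j^2)$, choosing $r_j\geq2^j$ successively so large that the partial products multiplied by $\widehat w$ converge in $\cS$. All derivatives of $\log\Pi$ of positive order are bounded, and $\Pi$ grows faster than every polynomial. Hence one may take $\widehat w_1=1/\Pi$ and $\widehat w_2=\Pi\widehat w$.

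Finally, the particle number is truncated. Computing the trace in plane waves gives
\begin{equation}\label{tracemoment}
\Tr\jb p^j\gin\lesssim L^d\qquad(j\geq0).
\end{equation}
By \eqref{SP} with $B=1$, each sector with $n>\bar n:=N^2L^d$ therefore has probability at most $e^{-n/2}$. On that sector the observables in the theorems have norm at most $nN^{O(1)}$, by \eqref{Wiener} and Proposition~\ref{linear} below. These sectors thus contribute $O(e^{-N})$ to the moments in question, and \emph{all operators are restricted to $n\leq\bar n$ from now on}. The state is represented by the vector
\[
\Psi_t:=e^{-itH/\hbar}\,\Gamma_0^{1/2}\,\mathbf 1_{n\leq\bar n}
\]
in the Hilbert space of Hilbert--Schmidt operators, on which observables act from the left.

\subsection{Bootstrap scheme}
The operators $X_t(a)$ obey an exact quadratic equation, the quantum Klimontovich equation of Golse and Paul \cite{GP}. Its linear part is removed by letting $a$ evolve backwards under \eqref{dual}. This use of the linearised flow is standard in fluctuation theory; see \cite{BH}, and \cite{DT} for long times in the presence of diffusion. The first ingredient is that the flow is almost bounded up to time $T$.

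\begin{proposition}[Linearised stability]\label{linear}
For $k\geq k_*$, $c\in\R^d$ and $0\leq s\leq\tau\leq T$,
\[
\|U(s,\tau)a\|_{k,s,c}\lesssim\Lambda^d\|a\|_{k,\tau,c}.
\]
\end{proposition}

The quadratic term costs a velocity derivative, of size $R$, and the square root of the volume $R^d$ that a symbol occupies. Over the time $T$, its relative size is thus $TR^{1+d/2}N^{-1/2}$. This explains the exponent $d+4$.

\subsubsection{The family of observables}
Set
\[
\varsigma:=N^{-1/2}\Lambda^{2d+2},\qquad\theta:=\Lambda^{-20d}=N^{-2\delta},\qquad\cC':=[-3L/4,3L/4]^d.
\]
Let $K$ be a large integer, fixed below. Put $k_{K+1}:=K+2k_*+2d+1$ and $k_i:=3k_{i+1}$ for $0\leq i\leq K$. Let $\cA_i(\tau)$ be the set of real $a\in\cS(\R^{2d})$ with $\|a\|_{k_i,\tau,c}\leq\Lambda^{-i}$ for some $c\in\cC$. Passing from $i$ to $i+1$ trades regularity for smallness. A \emph{path} is a family of operators
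\[
Y(s)=\varsigma^{-1}X_s\big(U(s,\tau)a\big),\quad0\leq s\leq\tau,\qquad\text{where }\tau\leq T,\ a\in\cA_i(\tau),\ 0\leq i\leq K.
\]
Let $\cB_s$ consist of the identity and of the values $Y(s)$ of all paths with $\tau\geq s$. Write
\[
\sD:=\p_s+\tfrac i\hbar[H,\cdot\,],\qquad Y\circ Y':=\tfrac12(YY'+Y'Y),\qquad F_z(s):=\varsigma^{-1}\Lambda^{-d}X_s(w_2^z).
\]

Fast particles are monitored by $P:=\max_j\jb{p_j}$, with $P=1$ when $n=0$. An operator $Z$ is called
\[
\text{\emph{tame} if }\ \|Z\|_*:=\|Z\|+\|P^KZP^{-K}\|\leq N^{O(1)},\qquad\text{\emph{negligible} if }\ \|ZP^{-K}\|\leq N^{O(1)}\Lambda^{-K}.
\]
The product of a tame and a negligible operator, in either order, is negligible.

\begin{proposition}[Closure of the family]\label{closure}
The following hold for $0\leq s\leq T$.
\begin{enumerate}[label=(\roman*)]
\item Every element of $\cB_s$ is tame.
\item For $Y,Y'\in\cB_s$ there are $\alpha\in[-1,1]$ and $Y''\in\cB_s$ such that $i[Y,Y']-\Lambda^{-1/2}(\alpha+Y'')$ is negligible.
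\item For $z\in\cC'$, the operator $F_z(s)$ is tame and differs from some $\widetilde F_z\in\cB_s$ by a negligible operator.
\item Every path satisfies $\|\sD Y(s)\|\leq N^{O(1)}$ and, up to a negligible operator,
\[
\sD Y(s)=\frac\theta T\int_{\cC'}\nu(z)\,\widetilde F_z\circ Y_z\,dz,\qquad\text{with }Y_z\in\cB_s,\quad0\leq\nu\leq1,\quad\int\nu\leq1.
\]
\item For every fixed $q\in\mathbb N$ and all $Y\in\cB_0$, $\|Y^q\Psi_0\|\leq1$.
\end{enumerate}
\end{proposition}

\subsubsection{The absorbed state}
By (iv), each moment of $Y$ is driven by a higher one. For classical particles the hierarchy could be closed by stopping the dynamics when the field first becomes large, in the spirit of \cite{BP}. Fields at different times do not commute, so no such stopping time is available here. It is replaced by an absorbing potential that acts on configurations with a large field.

Fix a power of two $q\geq2$ with $2\delta q\geq Ad+1$, so that $\theta^q|\cC'|\leq1$. Define $\Phi_t$ by
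\begin{equation}\label{absorbed}
\p_t\Phi_t=-\frac i\hbar H\Phi_t-W_t\Phi_t,\qquad\Phi_0=\Psi_0,\qquad W_t:=\frac{4q\,\theta^q}{T}\int_{\cC'}F_z(t)^q\,dz.
\end{equation}
Here $W_t$ is a smooth non-negative function of the positions, so $\|\Phi_t\|\leq1$.

\begin{proposition}[Bootstrap]\label{boot}
If $K$ is large enough in terms of $q,d,A$ and $\delta$, then for $0\leq t\leq T$,
\begin{align}
\|P^K\Phi_t\|^2&\lesssim NL^d,\tag{B1}\label{B1}\\
\sup_{Y\in\cB_t}\|Y^q\Phi_t\|&\lesssim1,\tag{B2}\label{B2}\\
\|\Phi_t-\Psi_t\|&\lesssim L^d\theta^q.\tag{B3}\label{B3}
\end{align}
\end{proposition}

The absorption yields \eqref{B1} and \eqref{B2}. The latter then shows that almost nothing has been absorbed, which is \eqref{B3}.

Estimate \eqref{B1} holds for every $K$. Consider a product $Z$ of at most $3q$ factors, one negligible and the others tame. By \eqref{B1}, $\|Z\Phi_t\|\lesssim N^{C_0q}\Lambda^{-K}$ with $C_0=C_0(d,A)$. The integer $K$ is fixed so large that, for all such products,
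\begin{equation}\label{negl}
\|Z\Phi_t\|\leq N^{-1}.
\end{equation}
The parameters are thus chosen in the order $q$, $K$, $\sigma$, $\ep_0$, $N_0$.

\subsection{Deduction of Theorems~\ref{main} and~\ref{RPA}}
\begin{proof}[Proof of Theorem~\ref{main}]
The norms increase with $m$, so assume $m\geq Ad/\delta$. Let $Y$ be either $\varsigma^{-1}\Lambda^{-d}X_t(b^{y,r})$ or $\varsigma^{-1}\Lambda^{-d}X_t(\varphi^y)$, with $y\in\cC$. After normalising $b$ and $\varphi$, the first lies in $\cB_t$ by \eqref{obsnorm}. By Lemma~\ref{cutoff} below, the second is tame and differs negligibly from $\varsigma^{-1}\Lambda^{-d}X_t(\chi\varphi^y)\in\cB_t$. For $q\geq m$, Proposition~\ref{boot} and \eqref{negl} give
\[
\|Y^m\Psi_t\|\leq\|Y^m\Phi_t\|+\|Y\|^m\|\Psi_t-\Phi_t\|\lesssim1+N^{C_0m+Ad-2\delta q}.
\]
Since $C_0$ does not depend on $q$ or $K$, the right-hand side is bounded when $q$ is large. Hence both $X_t(b^{y,r})$ and $X_t(\varphi^y)$ have $L^{2m}(\Gamma_t)$ norm $\lesssim\varsigma\Lambda^d\leq N^{-1/2+\delta/2}$.

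The Sobolev embedding on cubes of side about one gives, for each configuration of the particles,
\[
\sup_{y\in\cC}|X_t(\varphi^y)|^{2m}\lesssim\int_\cC\big(|X_t(\varphi^y)|^{2m}+|X_t((\nabla\varphi)^y)|^{2m}\big)\,dy.
\]
As $L^{d/2m}\leq N^{\delta/2}$, this proves \eqref{T1}.

By \eqref{damping}, $|(h_t,\varphi^y)|\lesssim\ep\jb t^{-d}$ and $|\nabla V_t|\lesssim\ep\jb t^{-d-1}$, while $|(f_t,b^{0,t})-(g+h_\infty,b)|\lesssim\ep\jb t^{-d/2}$. Since $\mu(\varphi^y)$ is periodic in $y$, estimates \eqref{T2}--\eqref{T4} follow from \eqref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{RPA}]
Let $Y$ be the path with $\tau=t$ and final symbol $\Lambda^{-d}\chi\varphi^y$ or $\Lambda^{-d}b^{y,r}$. Then
\[
e^{itH/\hbar}Y(t)\Psi_t-Y(0)\Psi_0=\int_0^te^{isH/\hbar}\,\sD Y(s)\,\Psi_s\,ds.
\]
Lemma~\ref{ordering} below, applied with both distinguished operators equal to the identity, and \eqref{B2} give $\|Y_1Y_2\Phi_s\|\lesssim1$ for $Y_1,Y_2\in\cB_s$. By Proposition~\ref{closure}(iv), \eqref{negl} and \eqref{B3}, with $q$ large,
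\[
\|\sD Y(s)\Psi_s\|\lesssim\theta/T+N^{-1}+N^{O(1)}\theta^q\lesssim\theta/T.
\]
The resulting error is $\lesssim\varsigma\Lambda^d\theta\leq N^{-1/2-\delta}$. Lastly, $\|X_t((1-\chi)\varphi^y)\Psi_t\|\lesssim N^{-1}$ by Lemma~\ref{cutoff}, \eqref{negl} and \eqref{B3}.
\end{proof}

Propositions~\ref{linear}, \ref{closure} and~\ref{boot} are proved in Sections~\ref{sec2}, \ref{sec3} and~\ref{sec4}, respectively.

\section{Linearised stability}\label{sec2}
This section concerns only the Hartree equation on the whole space.

\subsection{Transport estimates}
By a \emph{weight} $\varpi$ is meant an integer power of $\jb v$, $\jb{v/\Lambda}$ or $\omega_c$. Each weight satisfies, for some $j$,
\begin{equation}\label{weights}
|\varpi(x,v)-\varpi(x,v')|\lesssim|v-v'|\jb{v-v'}^j\varpi(x,v'),\qquad|v\cdot\nabla_x\varpi|\lesssim\varpi/T.
\end{equation}
The second bound uses $R\geq T\Lambda$. For real $u$, the operator $\Theta[u]$ is real and skew-adjoint on $L^2(\R^{2d})$, and it commutes with functions of $x$. Moreover
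\begin{equation}\label{Mop}
\Theta[u]a=-\sum_i\cM[\p_iu]\,\p_{v_i}a,\qquad\cM[u]a:=\int\widehat u(\xi)e^{i\xi\cdot x}\int_{-1/2}^{1/2}a(x,v+\lambda\hbar\xi)\,d\lambda\,\frac{d\xi}{(2\pi)^d}.
\end{equation}
Let $\cU(t,r)$ be the propagator of $\p_t+v\cdot\nabla_x+\Theta[V_t]$. It is conjugation by a one-particle Schr\"odinger flow whose potential has bounded derivatives of all orders, so it preserves $\cS(\R^{2d})$.

\begin{lemma}\label{transport}
For $r,t\in[0,T]$ and every weight $\varpi$,
\begin{align}
\|\varpi\,\Theta[\p^\alpha V_t]a\|&\lesssim\ep\jb t^{-d-1-|\alpha|}\|\varpi\nabla_va\|,\label{ThetaV}\\
\|\varpi\,\cU(t,r)a\|&\lesssim\|\varpi a\|.\label{Ubound}
\end{align}
For $u\in\cS(\R^d)$, $j\in\mathbb N$ and $x,z\in\R^d$,
\begin{equation}\label{local}
\big\|(\varpi\,\cM[u^z]a)(x,\cdot)\big\|_{L^2_v}\lesssim\jb{x-z}^{-j}\sum_{|\gamma|\leq j}\big\|(\varpi\,(\hbar\p_v)^\gamma a)(x,\cdot)\big\|_{L^2_v}.
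\end{equation}
\end{lemma}
\begin{proof}
By \eqref{damping}, $\int|\xi|^{1+|\alpha|}\jb\xi^{j+1}|\widehat{V_t}|\,d\xi\lesssim\ep\jb t^{-d-1-|\alpha|}$. Together with \eqref{Mop}, \eqref{weights} and Minkowski's inequality, this gives \eqref{ThetaV}. In the same way, \eqref{Theta} and \eqref{weights} give $\|[\Theta[V_t],\varpi]a\|\lesssim\jb t^{-d-1}\|\varpi a\|$. Along the flow, the derivative of $\|\varpi a\|$ is therefore bounded in modulus by $C(\jb t^{-d-1}+T^{-1})\|\varpi a\|$, which proves \eqref{Ubound}.

For \eqref{local}, multiply $\cM[u^z]a$ by $(x-z)^\alpha$ with $|\alpha|\leq j$ and integrate by parts in $\xi$. Each derivative falls on $\widehat u$ or produces $\lambda\hbar\p_v$. Minkowski's inequality and \eqref{weights} complete the proof.
\end{proof}

\begin{lemma}
For $t\in[0,T]$, $j\in\mathbb N$ and every multi-index $\gamma$,
\begin{align}
\|\jb v^jh_t\|&\lesssim1,\label{hmoments}\\
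\sup_x\big\|\jb v^M(\hbar\p_v)^\gamma\nabla_vh_t(x,\cdot)\big\|_{L^2_v}&\lesssim\ep\jb t^{1-d/2}\leq\ep\jb t^{-1/2}.\label{hdisp}
\end{align}
\end{lemma}
\begin{proof}
By Duhamel's formula, $h_t=\cU(t,0)\hin-\int_0^t\cU(t,r)\Theta[V_r]g\,dr$. Plancherel's theorem in $x$ gives $\|\jb v^j\Theta[V_r]g\|\lesssim\|\nabla V_r\|_{H^j}\lesssim\jb r^{-d/2-1}$. Thus \eqref{hmoments} follows from \eqref{Ubound}.

The function in \eqref{hdisp} has the form $G(x-tv,v)$. By \eqref{damping} and $\hbar t\leq1$, it satisfies $\|G\|_{H^d}\lesssim\ep\jb t$. Now
\[
\int|G(x-tv,v)|^2\,dv\leq\min\Big\{\int\sup_y|G(y,v)|^2\,dv,\ \ t^{-d}\int\sup_v|G(y,v)|^2\,dy\Big\}\lesssim\jb t^{-d}\|G\|_{H^d}^2.\qedhere
\]
\end{proof}

Estimate \eqref{hdisp} expresses the mechanism of \cite{BMM,S1}: for $d\geq3$, dispersion overcomes the linear growth of $\nabla_vh$.

\subsection{The response operator}
Skew-adjointness and \eqref{Mop} give
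\[
\phi_s[a](y)=-\operatorname{div}_y\big(a,\cM[w^y]\nabla_vf_s\big).
\]
Split $\phi_s=\phi^g+\phi^h_s$ according to $f_s=g+h_s$. By \eqref{local} and \eqref{hdisp}, both $\phi_s$ and $\phi^g$ have the form
\begin{equation}\label{kernel}
a\mapsto\int\mathcal K_s(y;x,v)a(x,v)\,dx\,dv,\qquad\|\p_y^\alpha\mathcal K_s(y;x,\cdot)\|_{L^2_v}\lesssim\jb{x-y}^{-j}.
\end{equation}
The same two bounds, the divergence form and Young's inequality give
\begin{equation}\label{phih}
\big\||\nabla|^{-1/2}\jb\nabla\phi^h_s[a]\big\|\lesssim\ep\jb s^{-1/2}\|\jb v^{-M}a\|.
\end{equation}
For the homogeneous part, set
\[
\beta(\xi,v):=\frac i\hbar\widehat w(\xi)\big(g(v-\tfrac{\hbar\xi}2)-g(v+\tfrac{\hbar\xi}2)\big),\qquad|\beta|+|\nabla_v\beta|\lesssim|\xi|\jb\xi^{-j}\jb v^{-j}.
\]
With hats denoting Fourier transforms in $x$,
\begin{equation}\label{beta}
\widehat{\Theta[w*\psi]g}=\beta\widehat\psi,\qquad\widehat{\phi^g[a]}(\xi)=\int\beta\,\widehat a\,dv,\qquad\int e^{it\xi\cdot v}\beta(\xi,v)\,dv=-\mathscr L(t,-\xi).
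\end{equation}

Since $w$ and $\hin$ are Schwartz functions, the Duhamel formula above shows that $h_t$ has derivatives and velocity moments of all orders in $L^2$. Hence \eqref{kernel} holds at every order if the constants may depend on $N$ and $\hbar$. The Dyson series built on $\cU$ therefore defines $U(s,\tau)$ on $\cS(\R^{2d})$, and the computations below are justified.

\subsection{Stability in $L^2$}
The following form of the averaging lemma \cite{GLPS} will be used. For every interval $I$ and $\xi\neq0$,
\begin{equation}\label{averaging}
\int\jb v^{-2M}\Big|\int_Ie^{ir\xi\cdot v}\psi(r)\,dr\Big|^2dv\lesssim\frac1{|\xi|}\int_I|\psi(r)|^2\,dr.
\end{equation}
To see this, integrate out the directions orthogonal to $\xi$, using $2M>d-1$, and apply Plancherel's theorem in the remaining one.

\begin{lemma}\label{L2}
For $l\geq0$ and $0\leq s\leq\tau\leq T$,
\[
\|\jb{v/\Lambda}^lU(s,\tau)a\|\lesssim\Lambda^d\|\jb{v/\Lambda}^la\|.
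\]
\end{lemma}
\begin{proof}
Write $a_t=U(t,\tau)a$ and $\phi_t=\phi_t[a_t]$, so that
\begin{equation}\label{Duh}
a_s=\cU(s,\tau)a+\int_s^\tau\cU(s,r)\chi\phi_r\,dr.
\end{equation}
The response is measured in the norm
\[
\|\phi\|_{\cX(s)}^2:=\int_s^\tau\big\||\nabla|^{-1/2}\jb\nabla\phi_t\big\|^2dt,
\]
which is finite because $\phi_t$ is a divergence.

\emph{Step 1: the response controls the symbol.} Let $b_t(x,v):=\int_s^t\chi(v)\phi_r(x-(t-r)v)\,dr$ for $s\leq t\leq\tau$. By \eqref{averaging},
\[
\|\jb v^{-M}b_t\|+\jb t^{-1}\|\jb v^{-M}\nabla_vb_t\|\lesssim\|\phi\|_{\cX(s)}.
\]
Since $(\p_t+v\cdot\nabla_x)b=\chi\phi$ and $b_s=0$,
\[
\int_s^\tau\cU(s,r)\chi\phi_r\,dr=\cU(s,\tau)b_\tau-\int_s^\tau\cU(s,r)\Theta[V_r]b_r\,dr.
\]
Apply \eqref{ThetaV} and \eqref{Ubound}, noting that $b_t$ is supported in $|v|\leq2\Lambda$. Then \eqref{Duh} gives
\begin{equation}\label{step1}
\|\jb v^{-M}a_s\|\lesssim\|a\|+\|\phi\|_{\cX(s)},\qquad
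\|\jb{v/\Lambda}^la_s\|\lesssim\|\jb{v/\Lambda}^la\|+\Lambda^M\|\phi\|_{\cX(s)}.
\end{equation}

\emph{Step 2: the Volterra equation.} Split $a_t=a_t^0+a^1_t$, where $a_t^0:=\int_t^\tau\chi(v)\phi_r(x+(r-t)v)\,dr$. Then
\[
(\p_t+v\cdot\nabla_x)a_t^1=-\Theta[V_t]a_t,\qquad a^1_\tau=a.
\]
By \eqref{beta},
\[
\widehat{\phi_t}(\xi)+\int_t^\tau\big(\mathscr L(r-t,-\xi)+\mathscr E(r-t,\xi)\big)\widehat{\phi_r}(\xi)\,dr=\widehat{\phi^g[a_t^1]}(\xi)+\widehat{\phi^h_t[a_t]}(\xi),
\]
where $\mathscr E(t,\xi)=\int(1-\chi)e^{it\xi\cdot v}\beta\,dv=O(\Lambda^{-k_*})$. The term with $\mathscr E$ defines an operator of norm $O(T/N)$ on $L^2(s,\tau)$. By \eqref{Penrose} and the Paley--Wiener theorem, the rest of the left-hand side has an inverse on $L^2(s,\tau)$ of norm at most $c_{\mathrm P}^{-1}$, as in \cite{BMM,S1}. Hence
\begin{equation}\label{step2}
\|\phi\|_{\cX(s)}\lesssim\|\phi^g[a^1]\|_{\cX(s)}+\|\phi^h[a]\|_{\cX(s)}.
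\end{equation}

\emph{Step 3: the source term.} Let $\psi$ satisfy $\int_s^\tau\||\nabla|^{1/2}\jb\nabla^{-1}\psi_t\|^2dt\leq1$. Solve
\[
(\p_t+v\cdot\nabla_x)b'_t=-\Theta[w*\psi_t]g,\qquad b'_s=0.
\]
By \eqref{beta} and \eqref{averaging}, $\|\jb v^Mb'_t\|+\jb t^{-1}\|\jb v^M\nabla_vb'_t\|\lesssim1$. Differentiating $(a^1_t,b'_t)$ in time gives
\[
\int_s^\tau\!\!\int\psi_t\,\phi^g[a_t^1]\,dy\,dt=(a,b'_\tau)-\int_s^\tau(a_t,\Theta[V_t]b'_t)\,dt.
\]
By duality, \eqref{ThetaV} and \eqref{step1},
\[
\|\phi^g[a^1]\|_{\cX(s)}\lesssim\|a\|+\ep\int_s^\tau\jb t^{-d}\|\jb v^{-M}a_t\|\,dt\lesssim\|a\|+\ep\|\phi\|_{\cX(s)}.
\]

\emph{Step 4: conclusion.} Insert the last bound, \eqref{phih} and \eqref{step1} into \eqref{step2}. For small $\ep$, the function $u(s):=\|a\|^2+\|\phi\|_{\cX(s)}^2$ satisfies
\[
u(s)\leq C\|a\|^2+C\ep^2\int_s^\tau\frac{u(t)}{1+t}\,dt.
\]
Thus $u(s)\leq C(1+T)^{C\ep^2}\|a\|^2\lesssim\Lambda^2\|a\|^2$, once $\ep$ is small in terms of $\delta$. Since $M+1\leq d$, the second bound in \eqref{step1} proves the lemma.
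\end{proof}

\subsection{Weights and derivatives}
\begin{proof}[Proof of Proposition~\ref{linear}]
Write $a_s=U(s,\tau)a$.

\emph{Weights.} For $0\leq j\leq k$ let
\[
I_j:=\sup_{s\leq\tau}\big\|\jb{(x-c)/R}^j\jb{v/\Lambda}^{k-j}a_s\big\|.
\]
Lemma~\ref{L2} gives $I_0\lesssim\Lambda^d\|\omega_c^ka\|$. For $|\alpha|=j\geq1$, the function $(x-c)^\alpha a_s$ solves \eqref{dual} with the source
\[
\big(v\cdot\nabla_x(x-c)^\alpha\big)a_s+\chi\big(\phi_s[(x-c)^\alpha a_s]-(x-c)^\alpha\phi_s[a_s]\big).
\]
Use \eqref{kernel} and $|(x-c)^\alpha-(y-c)^\alpha|\lesssim\jb{x-y}^j\jb{x-c}^{j-1}$. They show that the source, multiplied by $\jb{v/\Lambda}^{k-j}$, has norm $\lesssim\Lambda^{d/2}R^{j-1}I_{j-1}$. Duhamel's formula and Lemma~\ref{L2} yield
\[
I_j\lesssim\Lambda^d\|\omega_c^ka\|+\big(1+T\Lambda^{3d/2}/R\big)I_{j-1}.
\]
Since $R=T\Lambda^{2d}$, induction on $j$ gives
\begin{equation}\label{zeroth}
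\|\omega_c^ka_s\|\lesssim\Lambda^d\|\omega_c^ka\|.
\end{equation}

\emph{Derivatives.} The fields $\p_x$ and $J_s:=\p_v+s\p_x$ commute with free transport. Set
\[
\mathcal E(s):=R^{-k}\sum_{|\alpha|+|\beta|=k}\jb s^{|\alpha|}\|\omega_c^k\,\p_x^\alpha J_s^\beta a_s\|.
\]
The pairs $(\jb s\p_x,J_s)$ and $(\jb s\p_x,\p_v)$ are bounded linear combinations of each other. Also, the derivatives of $\omega_c^k$ along $\jb s\p_x/R$ and $\p_v/R$ are $O(\omega_c^k)$. Interpolation by integration by parts therefore gives
\begin{equation}\label{interp}
\|a_s\|_{k,s,c}\sim\mathcal E(s)+\|\omega_c^ka_s\|.
\end{equation}

Apply $\p_x^\alpha J_r^\beta$ to \eqref{dual} at time $r$. The result is a transport equation whose source consists of $\p_x^\alpha J_r^\beta(\chi\phi_r[a_r])$ and of constant multiples of
\[
r^{|\beta'|}\,\Theta[\p^{\alpha'+\beta'}V_r]\,\p_x^{\alpha-\alpha'}J_r^{\beta-\beta'}a_r,\qquad(\alpha',\beta')\neq0.
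\]
Multiply the source by $R^{-k}\jb r^{|\alpha|}\omega_c^k$. By \eqref{kernel}, the first term then has norm $\lesssim(T/R)^k\Lambda^{d/2}\|\omega_c^ka_r\|$. This is at most $T^{-1}\|\omega_c^ka_r\|$, because $k\geq k_*$. By \eqref{ThetaV}, the other terms have norm $\lesssim\jb r^{-d-1}\|a_r\|_{k,r,c}$. Since $\jb s\leq\jb r$ for $s\leq r$, estimate \eqref{Ubound} gives
\[
\mathcal E(s)\lesssim\mathcal E(\tau)+\int_s^\tau\big(\jb r^{-d-1}+T^{-1}\big)\|a_r\|_{k,r,c}\,dr.
\]
The proposition follows from \eqref{zeroth}, \eqref{interp} and Gr\"onwall's inequality.
\end{proof}

\subsection{Spatial decay of the perturbation}
The next lemma shows that the perturbation does not reach the boundary of the box before time $T$.

\begin{lemma}\label{far}
For $u\in\cS(\R^d)$, $k\geq k_*$, $t\leq T$ and $|z|\geq L/4$, one has $|(h_t,u^z)|\leq N^{O(1)}\Lambda^{-k}$.
\end{lemma}
\begin{proof}
Let $a_s$ solve \eqref{dual} with $\phi^g$ in place of $\phi_s$ and with $a_t=\chi u^z$. The proof of Proposition~\ref{linear} applies with the term $\phi^h$ omitted, so $\|a_s\|_{k,s,z}\lesssim\Lambda^{3d/2}$. Since $-(\Theta[V_s]g,a_s)=(h_s,\phi^g[a_s])$, equation \eqref{H} gives $\frac d{ds}(h_s,a_s)=(h_s,(1-\chi)\phi^g[a_s])$. Therefore
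\[
(h_t,u^z)=(h_t,(1-\chi)u^z)+(\hin,a_0)+\int_0^t\big(h_s,(1-\chi)\phi^g[a_s]\big)\,ds.
\]
The first and third terms are at most $N^{O(1)}\Lambda^{-k}$ by \eqref{hmoments} and \eqref{kernel}. Since $\jb{z/R}\lesssim\jb x\omega_z$, the second is $\lesssim(R/L)^k\|a_0\|_{k,0,z}$, and \eqref{scales} applies.
\end{proof}

\section{Estimates on the fluctuation operators}\label{sec3}

\subsection{Operator bounds and products}
\begin{lemma}\label{product}
Let $s\in[0,T]$ and let $a,b\in\cS(\R^{2d})$ be real. Abbreviate $\|a\|_k=\|a\|_{k,s,c}$ and $\|b\|_k=\|b\|_{k,s,c'}$, where the centres are arbitrary.
\begin{enumerate}[label=(\alph*)]
\item $\|\Op(b\per)\|\lesssim R^d\|b\|_{d+1}$ and $\|X_s(b)\|_*\lesssim N^2L^d\|b\|_{K+d+1}$.
\item There is $e\in\cS(\R^{2d})$ with $\Op(b\per)\Op(a\per)=\Op(e\per)$ and
\[
\|e\|_{k,s,c}\lesssim R^d\|a\|_k\|b\|_{2k+d+1},\qquad|(f_s,e)|\lesssim\|a\|_d\|b\|_d.
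\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $L\geq R$, the sum over $\ell\in L\Z^d$ of $\jb{(x-\ell)/R}^{-2d}$ is bounded. Hence
\begin{equation}\label{periodise}
\|\omega_c^{-d}b\per\|\lesssim\|b\per\|_{L^2(\T\times\R^d)}\lesssim\|\omega_{c'}^db\|.
\end{equation}
Write $b\per=\int e^{i(\xi\cdot x+\eta\cdot v)}\,d\pi_b(\xi,\eta)$, where $\pi_b$ is a measure on $(2\pi/L)\Z^d\times\R^d$. Put $\zeta:=\jb{\jb s\xi/R,\eta/R}$, and note that $L^{-d}\sum_\xi\int\zeta^{-2d-2}\,d\eta\lesssim R^{2d}$. The Cauchy--Schwarz inequality, Parseval's identity and \eqref{periodise} give
\begin{equation}\label{Wiener}
\int\zeta^j\,d|\pi_b|\lesssim R^d\|b\|_{j+d+1}.
\end{equation}
Likewise $f_s=\int e^{i(\xi\cdot x+\eta\cdot v)}\,d\pi_f$ for a measure $\pi_f$ on $\R^{2d}$. By \eqref{damping} and $s\leq R$,
\begin{equation}\label{Wienerf}
\int\jb{\xi,\eta/R}^d\,d|\pi_f|\lesssim1.
\end{equation}

The quantisation of $e^{i(\xi\cdot x+\eta\cdot v)}$ is unitary and shifts the momentum by $\hbar\xi$. Its conjugate by $P^K$ thus has norm $\lesssim\jb{\hbar\xi}^K\leq\zeta^K$. Moreover $|(f_s,b)|\lesssim\|b\|_{L^1}\lesssim R^d\|b\|_{d+1}$. Part (a) now follows from \eqref{Wiener} and $n\leq\bar n$.

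For a measure $\pi$, define
\[
\pi\star_\pm a:=\int e^{i(\xi\cdot x+\eta\cdot v)}\,a\big(x\pm\tfrac{\hbar\eta}2,v\mp\tfrac{\hbar\xi}2\big)\,d\pi(\xi,\eta).
\]
The Weyl relations show that the product in (b) is given by $e=\pi_b\star_+a$. Each rescaled derivative that falls on the exponential costs a factor $\zeta$. The translation changes $\omega_c$ by a factor $\lesssim\jb{\xi/R,\eta/R}\leq\zeta$. Hence $\|e\|_{k,s,c}\lesssim\|a\|_k\int\zeta^{2k}\,d|\pi_b|$, which is the first bound.

A change of variables gives $(f_s,\pi_b\star_+a)=(b\per,\pi_f\star_-a)$. By \eqref{Wienerf}, $\|\omega_c^d(\pi_f\star_-a)\|\lesssim\|\omega_c^da\|$. The second bound now follows from \eqref{periodise}.
\end{proof}

\begin{lemma}\label{cutoff}
For real $\varphi\in\cS(\R^d)$ and $s\in[0,T]$,
\[
\|X_s(\varphi)\|_*+\|X_s((1-\chi)\varphi)\|+\Lambda^K\|X_s((1-\chi)\varphi)P^{-K}\|\lesssim NL^d\|\varphi\|_{W^{K+d+1,1}}.
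\]
\end{lemma}
\begin{proof}
One has
\[
\Op((1-\chi)\varphi\per)=L^{-d}\sum_\xi\widehat\varphi(\xi)e^{i\xi\cdot x}(1-\chi)\big(p+\tfrac{\hbar\xi}2\big),\qquad L^{-d}\sum_\xi\jb\xi^K|\widehat\varphi(\xi)|\lesssim\|\varphi\|_{W^{K+d+1,1}},
\]
and the same expansion without the factor $1-\chi$. That factor vanishes unless $\Lambda\lesssim\jb p\jb\xi$. Since $n/N\leq NL^d$, this bounds the operator parts. The scalar parts are bounded by \eqref{hmoments} and the decay of $g$. In particular $|(f_s,(1-\chi)\varphi)|\lesssim\Lambda^{-K}(\|\varphi\|_{L^1}+\|\varphi\|_{L^2})$.
\end{proof}

\subsection{Initial fluctuations}
\begin{lemma}\label{initial}
For real $a\in\cS(\R^{2d})$, $c\in\cC$ and $q\in\mathbb N$,
\[
\|X_0(a)^q\Psi_0\|^{1/q}\lesssim N^{-1/2}\|a\|_{2k_*+d+1,0,c}.
\]
\end{lemma}
\begin{proof}
The first step is to show that every $e\in\cS(\R^{2d})$ satisfies
\begin{equation}\label{trace}
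\big|\Tr\Op(e\per)\gin-(f_0,e)\big|\lesssim N^{-2}\|e\|_{k_*,0,c}.
\end{equation}
Let $G_\xi(v)$ be the Fourier coefficients of $G=g+\hin\per$. They satisfy $\sum_\xi\|\p_v^\beta G_\xi\|_{L^\infty}\lesssim1$ for $|\beta|\leq k_*$. Computing in plane waves,
\[
\Tr\Op(e\per)\gin=\sum_\xi\Big(\frac{2\pi\hbar}L\Big)^d\sum_{\xi'}\big(\widehat e(-\xi,\cdot)\,G_\xi\big)\big(\hbar\xi'+\tfrac{\hbar\xi}2\big),\qquad\xi,\xi'\in\tfrac{2\pi}L\Z^d.
\]
The inner sum is a Riemann sum of mesh $2\pi\hbar/L$, and replacing it by the integral produces $(G,e)$. By Poisson summation, the total error is
\[
\lesssim(\hbar/L)^{k_*}\sum_{|\beta|\leq k_*}\|\p_v^\beta e\|_{L^1}\lesssim(R/L)^{k_*}R^d\|e\|_{k_*,0,c}.
\]
Next, $(G-f_0,e)=\sum_{\ell\neq0}(\hin^\ell,e)$, and $|c-\ell|\gtrsim|\ell|$ for these $\ell\in L\Z^d$. Each term is $\lesssim\jb{(c-\ell)/R}^{-k_*}\|e\|_{k_*,0,c}$, so the sum is $\lesssim(R/L)^{k_*}\|e\|_{k_*,0,c}$. Now \eqref{trace} follows from \eqref{scales}.

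Normalise $\|a\|_{2k_*+d+1,0,c}=1$ and let $B=\Op(a\per)$. Lemma~\ref{product}, \eqref{scales} and \eqref{trace} give
\[
\|B\|\lesssim N^{1/2},\qquad\Tr B^2\gin\lesssim1,\qquad|\Tr B\gin-(f_0,a)|\lesssim N^{-2}.
\]
If $|\lambda|\|B\|\leq1$, then $e^{\lambda B}-1\leq\lambda B+\lambda^2B^2$. Take $\lambda=\pm c_0N^{-1/2}$ with $c_0$ small. Then \eqref{SP} yields
\[
\Tr\Gamma_0\exp\big(\pm c_0N^{1/2}X_0(a)\big)\lesssim1,
\]
which bounds all moments of $N^{1/2}X_0(a)$.
\end{proof}

\subsection{The equation of motion}
\begin{lemma}\label{motion}
If $a_s$ solves \eqref{dual}, then
\[
\sD X_s(a_s)=\int_{\R^d}X_s(w_2^z)\circ X_s\big(\Theta[w_1^z]a_s\big)\,dz+X_s\big((1-\chi)\phi_s[a_s]\big).
\]
\end{lemma}
\begin{proof}
Let $\varrho_\xi:=N^{-1}\sum_je^{i\xi\cdot x_j}$. Up to a multiple of $n$, the potential energy is $\frac N2L^{-d}\sum_\xi\widehat w(\xi)\varrho_{-\xi}\varrho_\xi$. Since $\widehat w$ is even, its commutator with $\mu(a)$ equals
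\[
NL^{-d}\sum_\xi\widehat w(\xi)\,\varrho_{-\xi}\circ[\varrho_\xi,\mu(a)]=N\int_\cC\mu(w_2^z)\circ[\mu(w_1^z),\mu(a)]\,dz.
\]
Moreover $\frac{iN}\hbar[\mu(w_1^z),\mu(a)]=\sum_{\ell\in L\Z^d}\mu(\Theta[w_1^{z+\ell}]a)$. Unfolding the sum over $\ell$ gives
\[
\frac i\hbar[H,\mu(a)]=\mu(v\cdot\nabla_xa)+\int_{\R^d}\mu(w_2^z)\circ\mu(\Theta[w_1^z]a)\,dz.
\]
Substitute $\mu(\cdot)=X_s(\cdot)+(f_s,\cdot)$. As $w=w_1*w_2$ and constant potentials act trivially,
\[
\int(f_s,w_2^z)\,\Theta[w_1^z]a\,dz=\Theta[V_s]a,\qquad\int(f_s,\Theta[w_1^z]a)\,w_2^z\,dz=\phi_s[a].
\]
It follows that
\[
\frac i\hbar[H,\mu(a)]=\mu\big(v\cdot\nabla_xa+\Theta[V_s]a\big)+X_s(\phi_s[a])+\int X_s(w_2^z)\circ X_s(\Theta[w_1^z]a)\,dz.
\]
By \eqref{H}, $\p_s(f_s,a)=(f_s,v\cdot\nabla_xa+\Theta[V_s]a)$ for fixed $a$. Subtracting this identity and using \eqref{dual} proves the lemma.
\end{proof}

The $z$-integrals in this proof converge in operator norm, by Lemma~\ref{product}(a) and the next estimate.

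\begin{lemma}\label{quadratic}
For $k,l\geq0$,
\[
\sup_z\|\Theta[w_1^z]a\|_{k,s,c}+\int\Big\langle\frac{z-c}R\Big\rangle^l\|\Theta[w_1^z]a\|_{k,s,c}\,dz\lesssim R^{1+d/2}\|a\|_{k+l+2d+1,s,c}.
\]
\end{lemma}
\begin{proof}
Apply the Leibniz rule to \eqref{Mop}. A derivative $\jb s\p_x/R$ that falls on $w_1$ costs a bounded factor, and the derivative $\p_{v_i}$ costs a factor $R$. Use \eqref{local} with $j=l+2d$, together with $\hbar\leq R^{-1}$ and $\jb{(z-c)/R}\lesssim\jb{x-z}\omega_c$. This gives
\[
\Big\langle\frac{z-c}R\Big\rangle^{l+d}\|\Theta[w_1^z]a\|_{k,s,c}\lesssim R\,\big\|\jb{x-z}^{-d}G(x)\big\|_{L^2_x},
\]
where $G$ is independent of $z$ and $\|G\|\lesssim\|a\|_{k+l+2d+1,s,c}$. The right-hand side is $\lesssim R\|G\|$ in both $L^\infty_z$ and $L^2_z$. Since $\int\jb{(z-c)/R}^{-2d}\,dz\lesssim R^d$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{closure}}
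By Proposition~\ref{linear}, every element of $\cB_s$ other than the identity has the form $Y=\varsigma^{-1}X_s(a_s)$, where
\begin{equation}\label{level}
\|a_s\|_{k_i,s,c}\lesssim\Lambda^{d-i}\qquad\text{for some }i\leq K,\ c\in\cC.
\end{equation}
Conversely, let $e\in\cA_{i+1}(s)$. If $i<K$, then $\varsigma^{-1}X_s(e)\in\cB_s$, as the end point of a path with $\tau=s$. If $i=K$, this operator is negligible by Lemma~\ref{product}(a). In that case it is replaced below by $0\in\cB_s$.

\emph{Parts (i) and (v).} Part (i) follows from \eqref{level} and Lemma~\ref{product}(a). By Lemma~\ref{initial}, $\|Y^q\Psi_0\|^{1/q}\lesssim\varsigma^{-1}N^{-1/2}\Lambda^d=o(1)$, which gives (v).

\emph{Part (ii).} Let $Y=\varsigma^{-1}X_s(a_s)$ and $Y'=\varsigma^{-1}X_s(b_s)$ satisfy \eqref{level} with indices $i$ and $i'$. By antisymmetry, assume $i\geq i'$. Apply Lemma~\ref{product}(b) and subtract the adjoint identity. Since $2k_{i+1}+d+1\leq k_i\leq k_{i'}$, there is a real symbol $e$ such that
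\[
i[Y,Y']=\frac{\mu(e)}{\varsigma^2N}=\frac{(f_s,e)}{\varsigma^2N}+\varsigma^{-1}X_s\Big(\frac e{\varsigma N}\Big),\qquad|(f_s,e)|\lesssim\Lambda^{2d},\quad\|e\|_{k_{i+1},s,c}\lesssim R^d\Lambda^{2d-i}.
\]
The scalar term is $O(\Lambda^{-2d-4})$. As $R^d\leq N^{1/2}$, the symbol $e/(\varsigma N)$ has norm $\lesssim\Lambda^{-2-i}$, so it belongs to $\Lambda^{-1/2}\cA_{i+1}(s)$.

\emph{Part (iii).} Tameness follows from Lemma~\ref{cutoff}. Let $z'\in\cC$ be congruent to $z$ modulo $L\Z^d$, with $z'=z$ if $z\in\cC$. Set
\[
\widetilde F_z:=\varsigma^{-1}X_s\big(\Lambda^{-d}\chi w_2^{z'}\big).
\]
This operator lies in $\cB_s$ by \eqref{obsnorm}, and $F_{z'}-\widetilde F_z$ is negligible by Lemma~\ref{cutoff}. If $z'\neq z$, then $|z|,|z'|\geq L/4$. In that case $X_s(w_2^z)-X_s(w_2^{z'})=(h_s,w_2^{z'}-w_2^z)$ is negligible by Lemma~\ref{far}.

\emph{Part (iv).} Apply Lemma~\ref{motion}. By \eqref{kernel}, $\|\phi_s[a_s]\|_{W^{K+d+1,1}}\lesssim R^{d/2}\|a_s\|_{d,s,c}$, so the last term there is negligible by Lemma~\ref{cutoff}. The bound $\|\sD Y\|\leq N^{O(1)}$ follows from Lemmas~\ref{product}(a), \ref{cutoff} and~\ref{quadratic}.

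If $z\notin\cC'$, then $|z-c|\geq L/4$. By Lemma~\ref{quadratic} with $k=k_{K+1}$ and $l=K$, these $z$ contribute an operator of norm $N^{O(1)}(R/L)^K$, which is negligible.

For $z\in\cC'$, write $\Theta[w_1^z]a_s=\lambda(z)e_z$, where $\lambda(z):=\Lambda^{i+1}\|\Theta[w_1^z]a_s\|_{k_{i+1},s,c}$ and $e_z\in\cA_{i+1}(s)$. With $Y_z:=\varsigma^{-1}X_s(e_z)$, the remaining part of $\sD Y$ equals
\[
\frac\theta T\int_{\cC'}\nu(z)\,F_z\circ Y_z\,dz,\qquad\nu:=T\theta^{-1}\varsigma\Lambda^d\lambda.
\]
By Lemma~\ref{quadratic}, \eqref{level} and \eqref{scales},
\[
\|\nu\|_{L^1}+\|\nu\|_{L^\infty}\lesssim T\theta^{-1}\varsigma\Lambda^{2d+1}R^{1+d/2}=N^{-1/2}R^{2+d/2}\Lambda^{22d+3}\leq\Lambda^{3-6d}=o(1).
\]
By (iii), replacing $F_z$ by $\widetilde F_z$ produces a negligible error. \qed

\section{Energy estimates on the absorbed state}\label{sec4}
This section proves Proposition~\ref{boot}.

\subsection{Bootstrap estimate \eqref{B1}}
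Fix a sector $n\leq\bar n$ and a particle $j\leq n$. Represent $x_j$ by a point of $\cC$, and let $\mathsf U$ denote the potential energy in \eqref{MB}. For $\alpha\neq0$,
\[
\p_{x_j}^\alpha\mathsf U=\p^\alpha V_t(x_j)+\int_{\R^d}\p^\alpha w_1(x_j-z)\,X_t(w_2^z)\,dz-\frac1N\p^\alpha w\per(0).
\]
The region $z\notin\cC'$ contributes $O(N^{-1})$, since $|X_t(w_2^z)|\leq N^{O(1)}$ and $|x_j-z|\geq L/4$ there. On $\cC'$, use
\[
|X_t(w_2^z)|=\varsigma\Lambda^d|F_z|\leq\varsigma\Lambda^d\theta^{-1}\big(1+\theta^qF_z^q\big).
\]
Since $\delta<1/\kappa\leq1/7$, the quantity $T\varsigma\Lambda^d\theta^{-1}=N^{1/\kappa-1/2}\Lambda^{13d+2}$ is $o(1)$. Therefore
\begin{equation}\label{force}
|\p_{x_j}^\alpha\mathsf U|\leq C\jb t^{-d-1}+o(1)\big(T^{-1}+W_t\big).
\end{equation}
Also $\p_{x_j}^\alpha F_z=O(N^{-1/2})$, so $|\p_{x_j}^\alpha F_z^q|\leq o(1)(1+F_z^q)$. With $\theta^q|\cC'|\leq1$, this gives
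\begin{equation}\label{dW}
|\p_{x_j}^\alpha W_t|\leq o(1)\big(T^{-1}+W_t\big).
\end{equation}

Apply $p_j^\alpha$, $|\alpha|\leq K$, to \eqref{absorbed}. The commutator $\frac i\hbar[p_j^\alpha,\mathsf U]+[p_j^\alpha,W_t]$ has the form $\sum_{\beta<\alpha}G_{\alpha\beta}\,p_j^\beta$. By \eqref{force} and \eqref{dW}, the functions $G_{\alpha\beta}$ are bounded by the right-hand side of \eqref{force}. On the chosen sector it follows that
\[
\frac d{dt}\sum_{|\alpha|\leq K}\|p_j^\alpha\Phi_t\|^2\leq-(2-o(1))\sum_{|\alpha|\leq K}\|W_t^{1/2}p_j^\alpha\Phi_t\|^2+C\big(\jb t^{-d-1}+T^{-1}\big)\sum_{|\alpha|\leq K}\|p_j^\alpha\Phi_t\|^2.
\]
Apply Gr\"onwall's inequality and sum over $j$ and $n$. By \eqref{tracemoment},
\[
\|P^K\Phi_t\|^2\lesssim1+N\Tr\jb p^{2K}\gin\lesssim NL^d.
\]
This proves \eqref{B1} for every $K$. From now on, $K$ is fixed so that \eqref{negl} holds.

\subsection{Ordering of products}
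Fix $t$, write $\jb Z_\Phi:=\langle\Phi_t,Z\Phi_t\rangle$, and set
\[
\sM(t):=1+\sup_{Y\in\cB_t}\|Y^q\Phi_t\|^2.
\]
The next lemma is a substitute for Young's inequality for operators that almost commute. It allows every power of the field to be attached to one fixed observable $Y$, where the absorption controls it.

Given $Y,F\in\cB_t$ and $0\leq j\leq q$, a \emph{word of type $j$} is a product, in any order, of $2j$ marked copies of $Y$, $j$ marked copies of $F$, and $2(q-j)$ unmarked elements of $\cB_t$. Its length is $2q+j$.

\begin{lemma}\label{ordering}
Let $Y,F\in\cB_t$ and $D:=\|F^{q/2}Y^q\Phi_t\|^2$. For $0<\vartheta\leq1$ and every word $Z$ of type $j$,
\begin{equation}\label{word}
\vartheta^j|\jb Z_\Phi|\leq2\big(\sM(t)+\vartheta^qD\big).
\end{equation}
Moreover,
\begin{equation}\label{coercive}
\operatorname{Re}\jb{Y^{2q}F^q}_\Phi\geq\tfrac12D-\sM(t).
\end{equation}
\end{lemma}
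\begin{proof}
Let $S$ be the supremum of the left-hand side of \eqref{word} over all words of all types. It is finite by Proposition~\ref{closure}(i).

\emph{Reordering.} Exchange two adjacent factors in a word of type $j$. Nothing changes if both are marked copies of $Y$, or both are marked copies of $F$. Otherwise, by Proposition~\ref{closure}(ii) and \eqref{negl}, the expectation changes by at most
\[
\Lambda^{-1/2}\big(|\jb{Z'}_\Phi|+|\jb{Z''}_\Phi|\big)+N^{-1}.
\]
Here $Z'$ and $Z''$ are obtained by replacing the two factors by one element of $\cB_t$.

If both factors were unmarked, then $Z'$ and $Z''$ become words of type $j$ on appending the identity. If not, they have length $2q+j-1$ and retain at least $2j-1$ marked copies of $Y$ and $j-1$ marked copies of $F$. They are then words of type $j-1$. As $\vartheta^j\leq\vartheta^{j-1}$ and at most $9q^2$ exchanges are needed,
\begin{equation}\label{reorder}
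\text{any reordering of $Z$ changes }\vartheta^j\jb Z_\Phi\text{ by at most }o(1)(S+1).
\end{equation}

\emph{Repeated Cauchy--Schwarz.} Divide the factors of a word into $q$ blocks, namely $j$ triples $\{Y,Y,F\}$ of marked factors and $q-j$ pairs of unmarked ones. Write $q=2^r$. For $0\leq i\leq r$, let $S_i$ be the supremum of $\vartheta^j|\jb Z_\Phi|$ over the words that admit such a division in which the blocks fall into groups of $2^i$ identical blocks. Thus $S_0=S$.

If $i<r$, the number of groups is even. Reorder the word as $Z_1Z_2$, where each of $Z_1,Z_2$ contains half of the groups. Let $j_1$ and $j_2$ be their numbers of triples, so that $j_1+j_2=j$. Then
\[
\vartheta^j|\jb{Z_1Z_2}_\Phi|\leq\big(\vartheta^{2j_1}\jb{Z_1Z_1^*}_\Phi\big)^{1/2}\big(\vartheta^{2j_2}\jb{Z_2^*Z_2}_\Phi\big)^{1/2}\leq S_{i+1}.
\]
By \eqref{reorder}, $S_i\leq S_{i+1}+o(1)(S+1)$.

A word counted in $S_r$ consists of $q$ identical blocks. If they are triples, it can be reordered as $Y^qF^qY^q$, whose expectation is $D$. If they are pairs, it can be reordered as $Y_1^qY_2^q$, whose expectation has modulus at most $\sM(t)$. Therefore
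\[
S\leq\sM(t)+\vartheta^qD+o(1)(S+1),
\]
and \eqref{word} follows because $\sM(t)\geq1$.

Finally take $\vartheta=1$. Then \eqref{reorder} and \eqref{word} give $|\jb{Y^{2q}F^q}_\Phi-D|\leq o(1)(\sM(t)+D)$, which implies \eqref{coercive}.
\end{proof}

\subsection{Bootstrap estimate \eqref{B2}}
Let $Y=Y(t)$ be a path. Both $Y$ and $\sD Y$ are bounded, so \eqref{absorbed} gives
\begin{equation}\label{energy}
\frac d{dt}\jb{Y^{2q}}_\Phi=\sum_{i=0}^{2q-1}\jb{Y^i(\sD Y)Y^{2q-1-i}}_\Phi-2\operatorname{Re}\jb{Y^{2q}W_t}_\Phi.
\end{equation}
Insert the formula of Proposition~\ref{closure}(iv), and replace $F_z$ by $\widetilde F_z$ in $W_t$. By \eqref{negl}, the errors are $O(N^{-1})$. Put $D_z:=\|\widetilde F_z^{q/2}Y^q\Phi_t\|^2$.

The operator $Y^i(\widetilde F_z\circ Y_z)Y^{2q-1-i}$ is the mean of two words of type $1$ for the pair $(Y,\widetilde F_z)$. Apply \eqref{word} with $\vartheta=\theta$, and use $\nu\leq1$ and $\int\nu\leq1$. The first term of \eqref{energy} is then at most
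\[
\frac{4q}T\int_{\cC'}\nu(z)\big(\sM(t)+\theta^qD_z\big)\,dz\leq\frac{4q}T\sM(t)+\frac{4q\,\theta^q}T\int_{\cC'}D_z\,dz.
\]
By \eqref{coercive} and $\theta^q|\cC'|\leq1$, the second term is at most
\[
-\frac{8q\,\theta^q}T\int_{\cC'}\big(\tfrac12D_z-\sM(t)\big)\,dz\leq-\frac{4q\,\theta^q}T\int_{\cC'}D_z\,dz+\frac{8q}T\sM(t).
\]
The terms containing $D_z$ cancel, and so
\[
\frac d{dt}\|Y(t)^q\Phi_t\|^2\leq\frac{13q}T\sM(t).
\]
Every element of $\cB_t$ other than the identity lies on a path defined on $[0,t]$, and $\|Y(0)^q\Psi_0\|\leq1$ by Proposition~\ref{closure}(v). Hence $\sM^*(t):=\sup_{s\leq t}\sM(s)$ satisfies
\[
\sM^*(t)\leq2+\frac{13q}T\int_0^t\sM^*(s)\,ds.
\]
It follows that $\sM^*(T)\leq2e^{13q}$, which is \eqref{B2}.

\subsection{Bootstrap estimate \eqref{B3}}
By Proposition~\ref{closure}(iii), \eqref{negl} and \eqref{B2}, $\|F_z(s)^q\Phi_s\|\lesssim1$ for all $z\in\cC'$. Duhamel's formula for \eqref{absorbed} and the unitarity of $e^{-itH/\hbar}$ give
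\[
\|\Phi_t-\Psi_t\|\leq\int_0^t\|W_s\Phi_s\|\,ds\leq\frac{4q\,\theta^q}T\int_0^t\int_{\cC'}\|F_z(s)^q\Phi_s\|\,dz\,ds\lesssim L^d\theta^q.
\]
This proves Proposition~\ref{boot}, and with it Theorems~\ref{main} and~\ref{RPA}. \qed

\end{document}
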